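\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathrsfs,enumitem,titlesec}
\titleformat{\section}{\normalfont\fillast\scshape}{\thesection.}{.5em}{}
\titleformat{\subsection}[runin]{\normalfont\bfseries}{\thesubsection.}{.5em}{}[.]
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{exa}[thm]{Example}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\sh}{sh}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\D}{\mathscr{H}}
\newcommand{\Kb}{\mathcal{K}^{\mathrm{b}}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\hcat}{h_{\mathrm{cat}}}
\newcommand{\dt}{{\bullet}}

\title{\bfseries Reducing Rouquier complexes along curves}
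\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We show that, in characteristic zero, the size of the minimal Rouquier complex of a braid on $n$ strands is bounded by a power of the complexity of its action on curves, and that the best exponent has order $n^{3/2}$. The bound comes from a reduction indexed by letters of words in a free group, which depend only on the braid. As a consequence, the categorical entropy of a braid is at most $\frac23n^{3/2}$ times its topological entropy, and this is optimal up to a constant factor.
\end{abstract}

\section*{Introduction}

Rouquier \cite{Rou} attached to each braid $\beta$ a complex $F_\beta$ of Soergel bimodules, well defined up to homotopy. These complexes govern the braid group actions on category $\mathcal O$ and on sheaves over the flag variety. By a theorem of Khovanov \cite{Kho}, they also compute triply graded link homology.

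A braid word of length $\ell$ gives a representative of $F_\beta$ with $2^\ell$ Bott--Samelson terms. Maltoni \cite{Mal} showed that, for a positive word, one term for each subword is enough. He presented this as a step towards the \emph{minimal} complex, which is unknown in general. The number of subwords can still be exponential in $\ell$ for braids as simple as the powers of the full twist. So one would like to know how far a Rouquier complex can be reduced, and which feature of the braid decides this.

In this paper we answer the question for the classical braid groups $\Br_n$, with complex coefficients, up to a constant factor in an exponent.

\subsection{Complexity of a braid}
The group $\Br_n$ acts on the fundamental group of the $n$-punctured disc, which is free on the standard loops $\xi_1,\dots,\xi_n$. Let $\|\beta\|$ be the largest length of the reduced words $\beta^{\pm1}(\xi_i)$. It measures how much $\beta$ stretches curves (compare \cite{DW}). Let $\ell(\beta)$ be the length of $\beta$ in the Artin generators, and let $|F_\beta|$ be the number of indecomposable bimodules in the minimal complex of $F_\beta$. Put
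\[
h(\beta)=\lim_{k\to\infty}\tfrac1k\log\|\beta^k\|,\qquad
\hcat(\beta)=\limsup_{k\to\infty}\tfrac1k\log|F_{\beta^k}|.
\]
The first number is the \emph{topological entropy} of $\beta$: the logarithm of the largest dilatation of a pseudo-Anosov component, or zero if there is none \cite{FLP}. Following \cite{DHKK}, we call the second the \emph{categorical entropy}.

\subsection{Results}
Our main result is the following (see Theorems \ref{thm_size} and \ref{thm_opt} and Corollary \ref{cor_entropy}).

\begin{thm*}
For each $n$ there is a constant $C$ such that every $\beta\in\Br_n$ satisfies
\[
|F_\beta|\le C\,\|\beta\|^{\frac53n^{3/2}}
\qquad\text{and}\qquad
h(\beta)\le\hcat(\beta)\le\tfrac23\,n^{3/2}\,h(\beta).
\]
If $c<\frac{2\sqrt2}{15}$ and $n$ is large, then some $\beta\in\Br_n$ has $\hcat(\beta)>c\,n^{3/2}h(\beta)$. Hence the order $n^{3/2}$ is optimal in both upper bounds.
\end{thm*}

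In particular, the minimal complexes of the powers of $\beta$ grow polynomially if and only if $\beta$ has no pseudo-Anosov component. The first bound also holds for the dimension of the reduced triply graded homology of a knot obtained by closing $\beta$ (Corollary \ref{cor_HHH}).

The upper bounds rest on the following reduction (see Theorem \ref{thm_reduce}). Let $E$ be the Soergel bimodule of the longest permutation of the last $n-m$ strands.

\begin{thm*}
The complex $F_\beta E$ is an iterated cone of shifts of complexes $F_{\pi(z)}F_{\gamma(z)}E$. There is one of them for each choice $z$ of one letter from each of the words $\beta(\xi_1),\dots,\beta(\xi_m)$, the chosen letters having distinct indices. Here $\pi(z)$ is a permutation braid, and $\gamma(z)\in\Br_m$ satisfies $\|\gamma(z)\|\le4n^3\|\beta\|$.
\end{thm*}

On the Kazhdan--Lusztig cell of a partition, this removes the first row at the cost of a factor at most $\|\beta\|^n$. Koszul duality lets us remove the first column instead. A partition of $n$ is exhausted by $O(\sqrt n)$ such removals, which explains the exponent. Optimality is proved by a different method: the torsion points of elliptic curves give a vector-valued modular form of large negative weight, whose monodromy comes from the Hecke algebra.

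We do not determine the minimal complexes themselves, nor the best constant in front of $n^{3/2}$. Unlike the reduction of \cite{Mal}, our results are proved only in characteristic zero.

\subsection{Earlier work}
Khovanov and Seidel \cite{KS} described by curves the action of Rouquier complexes on the subregular cell. The inequality $h\le\hcat$ follows from their theorem, and the case $m=1$ of our reduction is close to it. For general $m$ the reduction is modelled on the homological representations of Lawrence \cite{Law} and Bigelow \cite{Big}. Floer-theoretic categorifications in the same spirit are given in \cite{ADLSZ,LS}. Our construction is algebraic and has the Hecke category on $m$ strands as coefficients. This is what allows rows and columns to alternate; rows alone would give an exponent of order $n^2$. For recent work starting from a braid word, see Maltoni's spectral sequence \cite{Mal2} and the algorithms of Kelom\"aki and Sch\"utz \cite{KelS}.

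The principle that a form of negative weight forces large monodromy is taken from Knopp and Mason \cite{KM}; see also \cite{EKMZ}. Lemma \ref{lem_gauge} is an elementary version of the restriction functor of \cite{BE}.

\section{Rouquier complexes and webs}

Throughout, $C$ denotes a constant which depends only on $n$ and may change from line to line.

\subsection{Notation for Soergel bimodules}
We refer to \cite{EMTW} for this paragraph. Let $R=\CC[x_1,\dots,x_n]$ and let $\D_n$ be the category of graded Soergel bimodules for $S_n$. Its indecomposable objects are the shifts of the $B_w$, for $w\in S_n$. Morphisms between the $B_w$ have non-negative degree, and those of degree zero are multiples of identities. We omit the symbol $\otimes_R$, and write $\boxtimes$ for the product $\D_m\times\D_r\to\D_{m+r}$. The Rouquier complex of a generator is $F_s=(B_s\to R(1))$, in cohomological degrees $0$ and $1$.

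Let $L_w$ be the additive functor sending a bimodule to the graded multiplicity space of $B_w$ in it. It kills the differential of a minimal complex. So, for $Z\in\Kb(\D_n)$, the number
\[
m^i_w(Z)=\dim H^i(L_w(Z))
\]
counts the shifts of $B_w$ in degree $i$ of the minimal complex of $Z$. We put $m_w(Z)=\sum_im_w^i(Z)$ and $|Z|=\sum_wm_w(Z)$.

We write $Z\sim Z'$ for homotopy equivalence up to internal and cohomological shifts. We say that $Z$ is \emph{built from} $Z_1,\dots,Z_r$ if it is an iterated cone of shifts of these, each used once. In that case $m_w(Z)\le\sum_jm_w(Z_j)$. Every complex is built from the terms of its minimal complex. Hence, if $\Phi$ is a composition of tensor products and $\boxtimes$-products with fixed complexes, then
\begin{equation}\label{eq_sub}
m_w(\Phi Z)\le\sum_ym_y(Z)\,m_w(\Phi B_y).
\end{equation}

\subsection{Notation for braids}\label{subs_braids}
Let $D=[0,n+1]\times[-1,1]$, with punctures at $(i,0)$ for $1\le i\le n$. The side $[0,n+1]\times\{-1\}$ is the \emph{front}, and we use it as a base point. The segment $\{i\}\times[0,1]$ is the $i$-th \emph{ray}. The loop $\xi_i$ crosses this ray once and misses the others, so the word of a path with ends on the front is read from its crossings with the rays.

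A braid is a motion of the punctures, hence a mapping class of $D$. Its diagram is seen from the front with time running upwards, and in $\beta\beta'$ the braid $\beta$ is on top. In the generator $\sigma_i$ the front strand joins the top right to the bottom left, and $F_{\sigma_i}=F_{s_i}$.

Clearly $\|\beta^{-1}\|=\|\beta\|$ and $\|\beta\beta'\|\le\|\beta\|\,\|\beta'\|$. In the trivial group $\Br_0$ we set $\|1\|=1$. If $\beta\ne1$, then multiplying by a suitable $\sigma_i^{\pm1}$ lowers the total length of the words $\beta(\xi_j)$; this is Artin's argument, see \cite[proof of Theorem 1.9]{Bir}. Therefore
\begin{equation}\label{eq_artin}
\ell(\beta)\le n\|\beta\|.
\end{equation}

\subsection{Webs}
A \emph{web} is a braid diagram whose strands carry non-negative integer labels and may merge or split, the total label being preserved. Strands labelled $0$ are erased, and strands labelled $1$ are called \emph{thin}. A sequence of labels stands for the corresponding ring of partially symmetric polynomials. A merge or a split stands for the larger of the two rings involved, seen as a bimodule, and a crossing stands for a Rickard complex. Tensoring from top to bottom, a web gives a complex of singular Soergel bimodules. For a diagram with only thin strands this is its Rouquier complex.

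We use the following standard facts; see \cite[\S2]{HRW}. Up to $\sim$, the complex of a web is unchanged by:
\begin{enumerate}[label=(W\arabic*),leftmargin=3.2em,itemsep=0pt]
\item associativity of merges and of splits, and commutation of distant pieces;
\item the braid-like Reidemeister moves II and III;
\item sliding a strand in front of, or behind, a merge or a split;
\item deleting a crossing of two strands which merge just below it.
\end{enumerate}
We need only one crossing explicitly. Take a strand labelled $a\ge1$ at the top left, and let $f$ be the monic polynomial whose roots are its $a$ variables. Let a thin strand pass in front of it, with variable $y$ at the top right and $x$ at the bottom left. If $\Lambda'$ is the ring at the top, the complex of this crossing is, up to shifts, the quotient map
\begin{equation}\label{eq_cross}
\Lambda'[x]/\big((x-y)f(x)\big)\longrightarrow\Lambda'[x]/\big(f(x)\big).
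\end{equation}

\subsection{A distinguished triangle}
Consider the following three webs, with labels $(a,b)$ at the top and $(1,a+b-1)$ at the bottom. We describe them downwards.
\begin{itemize}[itemsep=0pt]
\item[$N_1$:] merge the two strands, then split off a thin strand on the left.
\item[$N_2$:] split off a thin strand on the left of $a$, then merge $a-1$ with $b$.
\item[$N_3$:] split off a thin strand on the left of $b$, pass it in front of $a$, then merge $a$ with $b-1$.
\end{itemize}
Splitting a thin strand off a strand labelled $0$ gives the zero complex.

\begin{lem}\label{lem_mackey}
Up to shifts, there is a distinguished triangle $N_3\to N_1\to N_2$.
\end{lem}

\begin{proof}
This is clear if $a=0$ or $b=0$. Otherwise let $\Lambda$ be the ring at the top, and let $f$ and $g$ be the monic polynomials of the two top strands. Symmetric polynomials act in the same way on both sides. Together with the variable $x$ of the thin bottom strand, they generate the bottom ring. So we may regard our bimodules as $\Lambda[x]$-modules. Then $N_1=\Lambda[x]/(fg)$ and $N_2=\Lambda[x]/(f)$. By \eqref{eq_cross}, the complex $N_3$ is the surjection
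\[
\Lambda[x,y]/\big(g(y),(x-y)f(x)\big)\longrightarrow\Lambda[x,y]/\big(g(y),f(x)\big).
\]
The target is a sum of $b$ shifts of $N_2$. The source is generated by $1$, which is killed by $f(x)g(x)$, and by the elements $(y-x)y^i$ with $0\le i\le b-2$, which are killed by $f(x)$. It is free over $\Lambda$ of rank $(a+1)b=(a+b)+a(b-1)$. Hence it is the direct sum of $N_1$ and $b-1$ shifts of $N_2$.

Cancel by Gaussian elimination all invertible components between copies of $N_2$. We are left with a surjection $N_1\oplus N_2^{\oplus(c-1)}\to N_2^{\oplus c}$, with $c\ge1$, whose components between copies of $N_2$ have positive degree. These components vanish modulo the augmentation ideal of $\Lambda[x]$. Since $N_1$ is cyclic, $c=1$.
\end{proof}

\section{Reducing along arcs}

Fix $0\le m\le n$, and regard $\Br_m$ as acting on the first $m$ strands. We attach a complex to each system of $m$ arcs in the punctured disc, and show that cutting an arc gives a distinguished triangle.

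\subsection{Bracket words}
An \emph{arc system} is a family of $m$ disjoint embedded arcs in $D$ which avoid the punctures and meet the boundary exactly in their ends, all on the front. Isotopies may slide the ends along the front.

A \emph{bracket word} $\tau$ consists of $n$ dots and $m$ matched pairs of brackets, for instance $\dt(\dt(\dt\dt))\dt$. It defines an arc system $A_\tau$: the dots are the punctures, and each pair of brackets gives an arch passing behind the dots that it encloses. An arc system cuts $D$ into punctured discs, so it is isotopic to $\beta A_\tau$ for some $\beta$ and $\tau$.

\begin{dfn}
The web $W_\tau$ starts at the top with $n$ thin strands, one for each dot, which we call \emph{plain}. For each closing bracket, taken from left to right, do the following.
\begin{enumerate}[label=(\textit{\roman*}),itemsep=0pt]
\item Merge the plain strands descending from the dots inside this pair of brackets.
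\item Split off a thin strand on the left and call it \emph{free}. The remainder stays plain.
\item Move the new free strand in front of all plain strands on its left, placing it just to the right of the earlier free strands.
\end{enumerate}
Finally, merge all plain strands and split the result into $n-m$ thin strands.
\end{dfn}

Thus $W_\tau\in\Kb(\D_n)$, and it is zero if (\textit{ii}) is ever applied to the label $0$. For $\tau_0=(\dt)\cdots(\dt)\dt\cdots\dt$ we have $W_{\tau_0}\sim E$. More generally, if the brackets enclose $m$ distinct single dots, then $W_\tau\sim F_\pi E$ for a positive permutation braid $\pi$.

\begin{exa}
Let $n=2$ and $m=1$. The words $(\dt\dt)$, $(\dt)\dt$ and $\dt(\dt)$ give $B_s$, $R$ and $F_s$. The triangle of Lemma \ref{lem_mackey} is the definition of $F_s$.
\end{exa}

\subsection{The complex of an arc system}
The next statement allows us to define $W_A=F_\beta W_\tau$, up to $\sim$, whenever $A$ is isotopic to $\beta A_\tau$.

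\begin{pro}\label{pro_inv}
If $\beta A_\tau$ and $\beta'A_{\tau'}$ are isotopic, then $F_\beta W_\tau\sim F_{\beta'}W_{\tau'}$.
\end{pro}

\begin{proof}
We first treat two moves.

(a) Suppose that no bracket separates the dots $i$ and $i+1$ of $\tau$. Then $\sigma_i$ preserves $A_\tau$. In $W_\tau$ these two strands run side by side, passing only behind free strands, until they enter the same merge. A crossing between them slides down to that merge by (W2), and disappears by (W1) and (W4). So $F_{\sigma_i}W_\tau\sim W_\tau$.

(b) Let $\tau=U(Y)\dt V$ and $\tau'=U\dt(Y)V$, where the displayed brackets match. Let $\alpha$ be the motion taking the displayed dot to the left, behind the dots of $Y$. Then $\alpha A_\tau$ is isotopic to $A_{\tau'}$. In $F_\alpha W_\tau$, use (W2) and (W3) to slide the strand of this dot down, behind the part of the web produced by $(Y)$. Afterwards the free strands of $(Y)$ pass in front of it, as they do in $W_{\tau'}$. The only other change is one crossing between this strand and the plain strand left by $(Y)$. These two strands enter the same merge, so the crossing disappears as in (a). Hence $F_\alpha W_\tau\sim W_{\tau'}$.

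By (b), we may assume that in $\tau$ and $\tau'$ no dot directly follows a closing bracket. Then the dots of each complementary region are consecutive. The ends of the arcs determine the brackets, and the numbers of punctures in the regions determine the dots, so $\tau=\tau'$. Now $\beta^{-1}\beta'$ has a representative fixing $A_\tau$ pointwise. It is therefore a product of mapping classes of the complementary punctured discs, and these are generated by the $\sigma_i$ of (a).
\end{proof}

\subsection{Cutting an arc}
Let $c$ be an arc of a system $A$. Let $e$ be an embedded path from an interior point of $c$ to the front, otherwise disjoint from $A$ and from the punctures. The tripod $c\cup e$ contains two more arcs $c'$ and $c''$, each made of $e$ and one part of $c$. Replacing $c$ by them gives arc systems $A'$ and $A''$.

If we ignore the punctures, a motion of $m$ points in $D$ which starts and ends on the front defines an element of $\Br_m$. Let $\delta'$ be the motion which takes the right end of $c$ to the right end of $c'$ inside the tripod, and fixes the right ends of the other arcs. Define $\delta''$ in the same way.

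\begin{pro}\label{pro_cut}
The complex $W_A$ is built from $W_{A'}F_{\delta'}$ and $W_{A''}F_{\delta''}$.
\end{pro}

\begin{proof}
Applying a braid to the picture multiplies the three complexes on the left by the same Rouquier complex, and does not change $\delta'$ or $\delta''$. The tripod and the other arcs cut $D$ into punctured discs. So we may assume that $A,A',A''$ are, in some order, the systems of
\[
\tau_1=U(YZ)V,\qquad\tau_2=U(Y)ZV,\qquad\tau_3=UY(Z)V,
\]
where $Y$ and $Z$ have matched brackets. Let $a$ and $b$ be the total labels of the plain strands left by $Y$ and $Z$.

By (W1) and (W3), adjacent plain strands which enter the same merge may be merged earlier. Hence $W_{\tau_1}$ and $W_{\tau_3}$ are obtained by inserting $N_1$ and $N_3$ into one and the same surrounding web. Insert $N_2$ there instead, and slide its split upwards, behind the free strands of $Z$. By (W2) the result is $W_{\tau_2}F_\delta$, where in $\delta$, read upwards, the free strand of the displayed brackets moves to the left behind the free strands of $Z$. Lemma \ref{lem_mackey} now gives, up to shifts, a triangle
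\[
W_{\tau_3}\longrightarrow W_{\tau_1}\longrightarrow W_{\tau_2}F_\delta.
\]
The displayed arcs of $\tau_1$ and $\tau_3$ have their right end at the right foot of the tripod. That of $\tau_2$ has it at the middle foot. The motion from the right foot to the middle foot passes behind the right ends of the arcs of $Z$, so it is $\delta$. The statement follows by rotating the triangle, after multiplying it on the right by $F_\delta^{-1}$ if $A=A_{\tau_2}$.
\end{proof}

\subsection{The reduction}
Let $z$ be a set of $m$ interior points of $D$, and ignore the original punctures. A \emph{fan} for $z$ is a family of $m$ disjoint embedded paths from the front to the points of $z$. It gives a motion from the front to $z$. It also gives an ordered basis of $\pi_1(D\setminus z)$, made of loops which follow a path, go round its end and come back. If $\gamma\in\Br_m$ is the motion along one fan followed by the motion back along another, then $\gamma$ and $\gamma^{-1}$ are the two changes of basis.

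\begin{lem}\label{lem_fans}
If the two fans meet transversally in $N$ points outside $z$, then $\|\gamma\|\le m(2N+2)$.
\end{lem}

\begin{proof}
A basis loop of one fan crosses the other fan at most $2N+1$ times. Push the crossing points along the second fan to the front. The loop becomes a product of at most $2N+2$ paths in the simply connected region obtained by cutting $D$ along that fan. Each of these is, up to inversion, a product of at most $m$ consecutive elements of the second basis. The roles of the fans can be exchanged.
\end{proof}

\begin{thm}\label{thm_reduce}
Let $\beta\in\Br_n$. Let $z$ run over the choices of one letter from each of the reduced words $\beta(\xi_1),\dots,\beta(\xi_m)$ such that the chosen letters have distinct indices. There are positive permutation braids $\pi(z)$, and braids $\gamma(z)\in\Br_m$ with $\|\gamma(z)\|\le4n^3\|\beta\|$, such that $F_\beta E$ is built from the complexes $F_{\pi(z)}F_{\gamma(z)}E$.
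\end{thm}

\begin{proof}
For $m=0$ this follows from Proposition \ref{pro_inv}, so let $m\ge1$. We have $F_\beta E\sim W_A$ with $A=\beta A_{\tau_0}$. Put $A$ in minimal position with respect to the rays. Then the crossings of its $i$-th arc with the rays are the letters of $\beta(\xi_i)$.

Cutting $D$ along the rays gives a disc $\Pi$, in which the arcs break into disjoint chords. Call a chord \emph{inner} if it has no end on the front. Suppose that there are inner chords. They divide $\Pi$ into regions. One region contains the whole front, and some inner chord lies on its boundary. The other chords divide this region into pieces, each of which meets the front in an interval. So there is a path $e$ in $\Pi$ from an inner chord to the front, otherwise disjoint from the arcs.

Cut along $e$. The crossings of the arc $c$ are divided between $c'$ and $c''$, each receives at least one, and no new crossing appears. Apply Proposition \ref{pro_cut} and repeat with $A'$ and $A''$. The process stops when every arc has exactly one crossing. The final systems $A_z$ are thus indexed by all choices $z$ of one crossing on each arc of $A$, and $W_A$ is built from complexes $W_{A_z}F_{\gamma(z)}$.

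Each arc of $A_z$ consists of two chords joining its crossing to the front. So $A_z$ is isotopic to a system of arches around single punctures. If two points of $z$ lie on the same ray, the bracket word contains $((\dt))$ and $W_{A_z}=0$. Otherwise $W_{A_z}\sim F_{\pi(z)}E$, and $E$ commutes with $F_{\gamma(z)}$.

It remains to bound $\gamma(z)$. Each arc system met on the way from $A$ to $A_z$ contains a fan for $z$, made of the parts of its arcs between their right ends and $z$. At each cut, the product of the tripod with the other arcs is a contractible set of configurations. Hence the motion along the old fan is homotopic to the motion $\delta'$ (or $\delta''$) followed by the motion along the new fan. By induction, $\gamma(z)$ is the motion along the fan in $A$ followed by the motion back along the fan in $A_z$.

The first fan consists of at most $m\|\beta\|$ chords, and the second of $m$ chords. Identify $\Pi$ with a round disc, make the feet of the two fans distinct, and straighten all chords. This does not move them across $z$, which lies on the boundary of $\Pi$. The fans now meet at most $m^2\|\beta\|$ times outside $z$, and Lemma \ref{lem_fans} gives $\|\gamma(z)\|\le4m^3\|\beta\|$.
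\end{proof}

\section{The size of minimal complexes}

We now apply the reduction one cell at a time.

\subsection{Cells}
For a partition $\lambda$, let $\lambda'$ be its transpose and put $b(\lambda)=\sum_i(i-1)\lambda_i$. The function $b$ is strictly decreasing for the dominance order $\trianglelefteq$. Let $\sh(w)$ be the Robinson--Schensted shape of $w$, normalised so that the longest element $w_\lambda$ of a Young subgroup of type $\lambda$ has shape $\lambda$. We recall two facts on two-sided cells \cite{Geck,EMTW}.
\begin{enumerate}[label=(C\arabic*),leftmargin=3.2em,itemsep=0pt]
\item If a shift of $B_w$ is a summand of $BB_uB'$, with $B,B'\in\D_n$, then $\sh(w)\trianglerighteq\sh(u)$.
\item If $\sh(w)=\sh(u)$, then this happens for some Bott--Samelson bimodules $B$ and $B'$.
\end{enumerate}
Put
\[
|Z|_\mu=\sum_{\sh(w)=\mu}m_w(Z),\qquad
S_{\lambda,\mu}(\beta)=\sum_{\sh(u)=\lambda}|F_\beta B_u|_\mu,\qquad
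S_\lambda=S_{\lambda,\lambda}.
\]
By (C1), $S_{\lambda,\mu}=0$ unless $\lambda\trianglelefteq\mu$. Only the identity has shape $(1^n)$, so
\begin{equation}\label{eq_total}
|F_\beta|=\sum_\mu S_{(1^n),\mu}(\beta).
\end{equation}

\subsection{Removing a row}
Let $\mu$ be the partition of $m$ obtained from $\lambda$ by deleting its first row, of length $r=n-m$.

\begin{lem}\label{lem_row}
Let $d\ge0$. If $S_\mu(\gamma)\le C\|\gamma\|^d$ for all $\gamma\in\Br_m$, then $S_\lambda(\beta)\le C\|\beta\|^{m+d}$ for all $\beta\in\Br_n$.
\end{lem}

\begin{proof}
Let $M=B_{w_\mu}\boxtimes B_{w_{(r)}}$, an indecomposable bimodule of shape $\lambda$. Multiply Theorem \ref{thm_reduce} on the right by $B_{w_\mu}$. Then $F_\beta M$ is built from at most $\|\beta\|^m$ complexes
\[
F_\pi\,\big(F_\gamma B_{w_\mu}\boxtimes B_{w_{(r)}}\big),
\]
with $\pi$ in a finite set and $\|\gamma\|\le C\|\beta\|$. Let $B_y$ be a term of the minimal complex of $F_\gamma B_{w_\mu}$, so that $\sh(y)\trianglerighteq\mu$. By (C1) and (C2), the shape of $B_y\boxtimes B_{w_{(r)}}$ is $\sh(y)$ with an extra row of length $r$. If $\sh(y)\ne\mu$, this strictly dominates $\lambda$, so $B_y$ contributes nothing to $|\cdot|_\lambda$. By \eqref{eq_sub}, each of the complexes above has $|\cdot|_\lambda\le CS_\mu(\gamma)$. Hence $|F_\beta M|_\lambda\le C\|\beta\|^{m+d}$.

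Now let $\sh(u)=\lambda$, and write a shift of $B_u$ as a summand of $BMB'$ as in (C2). Since $B_s$ is built from $F_s$ and $R$, the bimodule $B$ is built from finitely many complexes $F_\alpha$. By (C1) and \eqref{eq_sub},
\[
|F_\beta B_u|_\lambda\le\sum_\alpha|F_{\beta\alpha}MB'|_\lambda\le C\sum_\alpha|F_{\beta\alpha}M|_\lambda\le C\|\beta\|^{m+d}.\qedhere
\]
\end{proof}

\subsection{Transposition}
Let $\mathcal O$ be the graded principal block for $\mathfrak{gl}_n$. Denote its indecomposable projective, simple and indecomposable injective objects by $P(w)$, $L(w)$ and $I(w)$, with $P(e)$ the dominant Verma module. Let $\mathsf C_s$ and $\mathsf T_s$ be the derived shuffling and twisting functors, which are self-equivalences of $\mathcal D^{\mathrm b}(\mathcal O)$. The following statements hold up to shifts.
\begin{enumerate}[label=(O\arabic*),leftmargin=3.2em,itemsep=0pt]
\item The category $\mathcal D^{\mathrm b}(\mathcal O)$ is the bounded homotopy category of Soergel modules, with $P(w)=\CC\otimes_RB_w$. Projective functors are right multiplications by Soergel bimodules, and $\mathsf C_s$ is right multiplication by $F_s^{-1}$ \cite{Soe,Rou}.
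\item The $\mathsf T_s$ commute with projective functors and with shuffling functors, and $\mathsf T_sP(e)\cong\mathsf C_sP(e)$ \cite{AS,MS}.
\item Koszul duality is a self-equivalence with $P(w)\mapsto L(w^\dagger)$ and $L(w)\mapsto I(w^\dagger)$, where $w^\dagger=w^{-1}w_0$ \cite{BGS}. It exchanges the shuffling and twisting actions \cite[\S6]{MOS}.
\end{enumerate}
In (O3) the two actions are matched up to the automorphisms $\sigma_i\mapsto\sigma_i^{-1}$ and $\sigma_i\mapsto\sigma_{n-i}$, according to conventions. This will not matter, because both automorphisms leave $S_\lambda$ unchanged: they are induced by the duality of $\D_n$, which fixes each $B_w$, and by conjugation by $w_0$.

\begin{lem}\label{lem_koszul}
We have $S_\lambda(\beta^{-1})=S_{\lambda'}(\beta)$.
\end{lem}

\begin{proof}
Write $\hom$ for the dimension of morphisms summed over all shifts. The functor $\CC\otimes_R-$ preserves minimal complexes, so $m_w(Z)=\hom(\CC\otimes_RZ,L(w))$. By (O1) and (O2), $\mathsf T_s^{\pm1}$ sends $\CC\otimes_RZ$ to $\CC\otimes_RF_s^{\mp1}Z$ whenever $Z$ is a product of Rouquier complexes and Soergel bimodules.

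Let $\mathsf C$ be right multiplication by $F_\beta$, and let $\mathsf T$ be the Koszul dual composition of twisting functors. Then
\begin{align*}
m_w(B_uF_\beta)=\hom(\mathsf CP(u),L(w))&=\hom(\mathsf TL(u^\dagger),I(w^\dagger))\\
&=\hom(P(w^\dagger),\mathsf TL(u^\dagger))\\
&=\hom(\mathsf T^{-1}P(w^\dagger),L(u^\dagger))=m_{u^\dagger}(F_{\beta^\dagger}B_{w^\dagger}),
\end{align*}
where $\beta^\dagger$ is the image of $\beta$ under a composition of the two automorphisms above. The third equality holds because both sides count $L(w^\dagger)$ in the cohomology of $\mathsf TL(u^\dagger)$.

Sum over $u$ and $w$ of shape $\lambda$. Since $\sh(w^\dagger)=\sh(w)'$, the right side gives $S_{\lambda'}(\beta)$. Duality followed by the exchange of the left and right actions sends $B_uF_\beta$ to $F_{\beta^{-1}}B_{u^{-1}}$ and $B_w$ to $B_{w^{-1}}$. So the left side gives $S_\lambda(\beta^{-1})$.
\end{proof}

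Define $d(\emptyset)=0$ and $d(\lambda)=\min_\mu\big(|\mu|+d(\mu)\big)$, where $\mu$ is obtained from $\lambda$ by deleting either the first row or the first column. Notice that $d(\lambda)=d(\lambda')$. Let $d_n$ be the maximum of $d$ on the partitions of $n$.

\begin{pro}\label{pro_diag}
We have $S_\lambda(\beta)\le C\|\beta\|^{d(\lambda)}$, and $d_n\le\frac23n^{3/2}$.
\end{pro}

\begin{proof}
We prove both statements by induction on $n$. By Lemma \ref{lem_koszul} we may transpose $\lambda$, so that the minimum defining $d(\lambda)$ is attained by deleting a row. Then Lemma \ref{lem_row} gives the first statement.

The first row or the first column of $\lambda$ has at least $\sqrt n$ boxes. So $d(\lambda)\le m+\frac23m^{3/2}$ for some $m\le n-\sqrt n$. Finally,
\[
\tfrac23\big(n^{3/2}-m^{3/2}\big)=\int_m^n\sqrt t\,dt\ge\sqrt m\,\sqrt n\ge m.\qedhere
\]
\end{proof}

\subsection{Passing between cells}
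Let $\Theta$ be the Rouquier complex of the full twist. We use the following result of Elias and Hogancamp \cite{EH} (see also \cite[\S4]{BFO}).
\begin{enumerate}[label=(C3),leftmargin=3.2em]
\item If $\sh(u)=\lambda$, then the minimal complex of $\Theta B_u$ has exactly one term of shape $\lambda$. It is a shift of $B_u$, in cohomological degree $2b(\lambda)$.
\end{enumerate}

\begin{lem}\label{lem_off}
If $\lambda\vartriangleleft\mu$, then
\[
S_{\lambda,\mu}(\beta)\le C\,(\ell(\beta)+1)\Big(\sum_{\lambda\vartriangleleft\nu\trianglelefteq\mu}S_{\nu,\mu}(\beta)+\sum_{\lambda\trianglelefteq\nu\vartriangleleft\mu}S_{\lambda,\nu}(\beta)\Big).
\]
\end{lem}

\begin{proof}
Suppose that a complex $V$ of vector spaces has a finite filtration whose subquotients are $V_0,\dots,V_r$, in any order. The long exact sequences give
\begin{equation}\label{eq_error}
\sum_i\big|\dim H^i(V)-\dim H^i(V_0)\big|\le\sum_{j\ge1}\dim H^*(V_j).
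\end{equation}
Let $\sh(u)=\lambda$ and $\sh(w)=\mu$. Put $Z=F_\beta B_u$, $f(i)=m^i_w(Z)$ and $g(i)=m^i_w(\Theta Z)$. Let $\Sigma$ be the expression in large brackets in the statement. We compare $g$ with $f$ in two ways.

First, the full twist is central in $\Br_n$, so $\Theta Z\cong F_\beta(\Theta B_u)$. Filter the minimal complex of $\Theta B_u$ by its terms. By (C1), (C3) and \eqref{eq_error},
\[
\sum_i|g(i)-f(i-2b(\lambda))|\le C\Sigma.
\]

Second, $B\mapsto L_w(\Theta B)$ is a bounded complex of graded additive functors on $\D_n$. Its $i$-th cohomology is a functor whose value on $B_y$ has dimension $m_w^i(\The\!ta B_y)$. It therefore has a finite composition series, in which the shifts of $L_y$ occur that many times. By (C1) and (C3), the factor $L_w$ occurs once, for $i=2b(\mu)$, and all other factors have $\sh(y)\vartriangleleft\mu$. Evaluation on $Z$ is exact in the functor, so \eqref{eq_error} gives
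\[
\sum_i|g(i)-f(i-2b(\mu))|\le C\Sigma.
\]

Hence $\sum_i|f(i)-f(i+t)|\le C\Sigma$, where $t=2b(\lambda)-2b(\mu)>0$. As $f$ has finite support, telescoping shows that $f(i)\le C\Sigma$ for every $i$. Since $Z$ lives in at most $\ell(\beta)+1$ cohomological degrees, the lemma follows.
\end{proof}

\subsection{The upper bounds}
We can now put the cells together.

\begin{thm}\label{thm_size}
For every $\beta\in\Br_n$,
\[
|F_\beta|\le C\,(\ell(\beta)+1)^{n^{3/2}}\,\|\beta\|^{d_n}.
\]
In particular $|F_\beta|\le C\|\beta\|^{\frac53n^{3/2}}$.
\end{thm}

\begin{proof}
Let $k$ be the length of a longest chain from $\lambda$ to $\mu$ in the dominance order. Proposition \ref{pro_diag} and Lemma \ref{lem_off} give $S_{\lambda,\mu}(\beta)\le C(\ell(\beta)+1)^k\|\beta\|^{d_n}$, by induction on $k$. Write $n=a(a+1)/2+r$ with $0\le r\le a$. By \cite{GK}, a longest chain of partitions of $n$ has length $(a^3-a)/3+ar$, which is at most $(2n)^{3/2}/3\le n^{3/2}$. Now use \eqref{eq_total}. The last statement follows from \eqref{eq_artin} and Proposition \ref{pro_diag}.
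\end{proof}

\begin{cor}\label{cor_entropy}
We have $h(\beta)\le\hcat(\beta)\le d_n\,h(\beta)$. If $h(\beta)=0$, then $|F_{\beta^k}|$ is bounded by a polynomial in $k$.
\end{cor}

\begin{proof}
The upper bound holds because $\ell(\beta^k)\le k\ell(\beta)$. If $h(\beta)=0$, then a power of $\beta$ is a multitwist, so $\|\beta^k\|=O(k)$.

The action of Khovanov and Seidel is the action of Rouquier complexes on an additive module category over $\D_n$ \cite{KS,Rou}. So its generating projectives satisfy $\hom(P_i,F_\beta P_j)\le C|F_\beta|$. By \cite[Theorem 1.1]{KS}, the left side is twice the geometric intersection number of $c_i$ and $\beta c_j$, where the $c_i$ are the segments joining consecutive punctures. These segments fill the punctured disc. Hence, for the powers of $\beta$, the sum of these intersection numbers has exponential growth rate $h(\beta)$ \cite{FLP}.
\end{proof}

\begin{exa}
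Since $d_3=1$, the two entropies agree for all braids on three strands.
\end{exa}

\begin{cor}\label{cor_HHH}
If the closure of $\beta$ is a knot, then its reduced triply graded homology has dimension at most $C|F_\beta|$. So it satisfies the bounds of Theorem \ref{thm_size}.
\end{cor}

\begin{proof}
Let $K$ be the complex obtained by applying Hochschild homology to each term of the minimal complex of $F_\beta$. The reduced homology is that of $\overline K=K\otimes^{\mathbb L}_{\CC[x_1]}\CC$ \cite{Kho}. On $F_\beta$, left multiplication by $x_i$ is homotopic to right multiplication by the variable at the other end of its strand. As the closure is connected, each $x_i-x_1$ is null-homotopic on $K$ by an $R$-linear homotopy. Taking the cones of these maps one after another, $K\otimes_R^{\mathbb L}\CC$ is a sum of $2^{n-1}$ shifts of $\overline K$. Its homology has dimension at most $|F_\beta|\cdot\max_w\dim\mathrm{Tor}^R_*(\mathrm{HH}_*(B_w),\CC)$.
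\end{proof}

\section{Optimality of the exponent}

Let $D_n$ be the least non-negative number such that $\hcat\le D_n\,h$ on $\Br_n$. Any bound of the form $|F_\beta|\le C(\ell(\beta)+1)^C\|\beta\|^d$ forces $d\ge D_n$. Adding an idle strand changes neither $|F_\beta|$ nor $\|\beta\|$, so $D_n$ is non-decreasing. In this section we bound it from below.

\subsection{The Knizhnik--Zamolodchikov equations}
Fix an irrational number $\kappa\in(0,1)$. For a finite-dimensional $S_k$-module $U$, consider the flat system
\[
d\Psi=\omega_k\Psi,\qquad\omega_k=\kappa\sum_{i<j\le k}(i\,j)\;d\log(y_i-y_j),\tag{$\mathrm{KZ}_k$}
\]
for multivalued $U$-valued functions of distinct $y_1,\dots,y_k\in\CC$. The group $\Br_k$ acts on the solutions by analytic continuation combined with the action of $S_k$. This action factors through the Hecke algebra at $v=e^{\pm\pi i\kappa}$ \cite{Koh}. In that algebra a braid $\beta$ is a sum of $|F_\beta|$ terms $\pm v^jb_w$, where the $b_w$ form the Kazhdan--Lusztig basis. Applying this to the powers of $\beta$, and using $|v|=1$, we get:
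\begin{equation}\label{eq_spec}
\text{the spectral radius of $\beta$ on the solutions is at most }e^{\hcat(\beta)}.
\end{equation}

For a partition $\nu$ of $k$, put
\[
\theta(\nu)=(1-\kappa)\,b(\nu)+\kappa\,b(\nu'),\qquad\theta_k=\min_{\nu\vdash k}\theta(\nu).
\]
This number combines two classical facts about the irreducible $S_k$-module of type $\nu$. It first occurs in $\CC[y_1,\dots,y_k]$ in degree $b(\nu)$, and the sum of all transpositions acts on it by $b(\nu')-b(\nu)$.

The number $\theta_k$ is the sum of the $k$ smallest values of $(1-\kappa)i+\kappa j$ on $\ZZ_{\ge0}^2$. Counting lattice points in triangles gives
\begin{equation}\label{eq_theta}
\theta_k=\eta\,k^{3/2}+O(k),\qquad\eta=\tfrac23\sqrt{2\kappa(1-\kappa)}.
\end{equation}

\subsection{Orders of vanishing}
Let $0<l<k$ and write $y=(y',y'')\in\CC^l\times\CC^{k-l}$. Let $c\in\CC^{k-l}$ have distinct non-zero coordinates.

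\begin{lem}\label{lem_gauge}
Near $(0,c)$ there is a holomorphic map $G$ to $\mathrm{GL}(U)$, equivariant for $S_l$ acting by conjugation, such that the solutions of $(\mathrm{KZ}_k)$ are the products $G(y)\Psi'(y')$ with $\Psi'$ a solution of $(\mathrm{KZ}_l)$.
\end{lem}

\begin{proof}
We have $\omega_k=\omega_l+\alpha$, with $\alpha$ holomorphic and $S_l$-equivariant near $(0,c)$. Let $\epsilon$ be the Euler vector field of $y'$, and let $\Omega$ be the sum of the transpositions of $S_l$. Then $\omega_l(\epsilon)=\kappa\Omega$, and $\alpha(\epsilon)$ vanishes on $y'=0$. The operator $\mathrm{ad}\,\Omega$ has integer eigenvalues, so $j-\kappa\,\mathrm{ad}\,\Omega$ is invertible for every integer $j\ge1$. Hence the regular singular equation
\[
\epsilon G=(\kappa\Omega+\alpha(\epsilon))G-\kappa G\Omega,\qquad G(0,y'')=1,
\]
has a unique holomorphic solution. By uniqueness it is equivariant.

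The flat form $\tilde\omega=G^{-1}\omega_kG-G^{-1}dG$ satisfies $\tilde\omega(\epsilon)=\kappa\Omega$. So its Lie derivative along $\epsilon$ is $\kappa[\Omega,\tilde\omega]$, and its homogeneous components of degree $j\ge1$ in $y'$ vanish. Thus $\tilde\omega=\omega_l+\alpha|_{y'=0}$. The last form is holomorphic and flat, depends only on $y''$, and commutes with $S_l$. Multiplying $G$ on the right by its fundamental solution, normalised to be $1$ at $c$, removes it.
\end{proof}

\begin{lem}\label{lem_vanish}
Let $k=k_0>k_1>\dots>k_r>k_{r+1}=0$. Let $y(t)$ be holomorphic near $t=0$, with
\[
y_i(t)=t^j\big(c_i+O(t)\big)\qquad\text{for }k_{j+1}<i\le k_j,
\]
where the $c_i$ in each of these ranges are distinct and non-zero. Let $p(t,y)$ be a holomorphic $S_{k_1}$-equivariant map to $U^*$, defined near $(0,y(0))$. Then every solution $\Psi$ of $(\mathrm{KZ}_k)$ satisfies
\[
\big\langle p(t,y(t)),\Psi(y(t))\big\rangle=O\big(|t|^{\theta_{k_1}+\dots+\theta_{k_r}}\big)
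\]
as $t\to0$ with bounded argument.
\end{lem}

\begin{proof}
We use induction on $r$. If $r=0$, then $y(0)$ has distinct coordinates and the pairing is bounded. Otherwise apply Lemma \ref{lem_gauge} with $l=k_1$. The pairing becomes $\langle\tilde p(t,y'(t)),\Psi'(y'(t))\rangle$, where
\[
\tilde p(t,y')=G(y',y''(t))^*\,p(t,y',y''(t))
\]
is holomorphic near $(0,0)$ and $S_l$-equivariant. Decompose $U$ into isotypic components for $S_l$. By equivariance, the component $\tilde p_\nu$ vanishes to order at least $b(\nu)$ at $y'=0$. The component $\Psi'_\nu$ is homogeneous of degree $\kappa(b(\nu')-b(\nu))$. Writing $y'(t)=t\,u(t)$, the pairing is therefore
\[
\sum_{\nu\vdash l}t^{\theta(\nu)}\big\langle t^{-b(\nu)}\tilde p_\nu(t,t\,u(t)),\Psi'_\nu(u(t))\big\rangle.
\]
The map $(t,u)\mapsto t^{-b(\nu)}\tilde p_\nu(t,tu)$ is holomorphic near $(0,u(0))$ and equivariant. The curve $u(t)$ satisfies the hypothesis for $k_1>\dots>k_{r+1}$. The induction hypothesis concludes the proof.
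\end{proof}

\subsection{A modular form of negative weight}
Let $N=2M+1$ and $n=(N^2-1)/2=MN+M$. For $\tau$ in the upper half plane, let $y(\tau)\in\CC^n$ list the values of $(2\pi i)^{-2}\wp(\,\cdot\,;\tau)$ at the non-zero $N$-torsion points of $\CC/(\ZZ+\ZZ\tau)$, taken up to sign. These values are distinct. We lift $y(\tau)$ to the universal cover of the configuration space.

Let $g=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\mathrm{SL}_2(\ZZ)$. The point $y(g\tau)$ is a permutation of $(c\tau+d)^2y(\tau)$. After choosing a branch of $\log(c\tau+d)$, their lifts differ by a braid $\beta_g\in\Br_n$, independent of $\tau$.

The maps $(s,s')\mapsto\wp(s\tau+s';\tau)$ identify the sphere with $(\mathbb R^2/\ZZ^2)/{\pm1}$, continuously in $\tau$. So, up to conjugation and full twists, $\beta_g$ is induced by a linear map with the same eigenvalues as $g$. Mark also the images of the $2$-torsion points, which cannot lower the entropy. This map is then periodic, or a root of a multitwist, or pseudo-Anosov with dilatation the spectral radius of $g$. Hence
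\begin{equation}\label{eq_anosov}
h(\beta_g^{\pm1})\le\log\|g\|,
\end{equation}
where $\|g\|$ is the operator norm.

Choose $\lambda\vdash n$ with $\theta(\lambda)=\theta_n$, and let $U$ be the irreducible module of type $\lambda$. The Specht polynomials define an equivariant map $p\colon\CC^n\to U^*$, homogeneous of degree $b(\lambda)$. They are products of differences $y_i-y_j$. So $p$ is translation invariant, and it does not vanish where the $y_i$ are distinct. For a solution $\Psi$ of $(\mathrm{KZ}_n)$, the function $\langle p,\Psi\rangle$ is translation invariant and homogeneous of degree $\theta_n$. Let $\Delta(\tau)$ be the modular discriminant, fix a branch of its logarithm, and put
\[
\varepsilon=\frac1N\sum_{j=1}^M\theta_{jN},\qquad w=12\varepsilon-2\theta_n,\qquad
f_\Psi(\tau)=\Delta(\tau)^{-\varepsilon}\,\langle p,\Psi\rangle(y(\tau)).
\]

\begin{pro}\label{pro_form}
The $f_\Psi$ form a non-zero space of holomorphic functions, bounded on the standard fundamental domain of $\mathrm{SL}_2(\ZZ)$. This space is stable under the operators
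\[
(\rho(g)f)(\tau)=(c\tau+d)^wf(g\tau),
\]
and the spectral radius of $\rho(g)$ is at most $\|g\|^{D_n}$.
\end{pro}

\begin{proof}
The space is non-zero because $p(y(\tau))\ne0$ and the solutions span $U$ at each point. Put $t=e^{2\pi i\tau/N}$, $q=t^N$ and $\zeta=e^{2\pi i/N}$. At the torsion point $(j\tau+k)/N$, with $u=\zeta^kt^j$, we have
\[
\frac{\wp}{(2\pi i)^2}-\frac1{12}=\sum_{r\in\ZZ}\frac{q^ru}{(1-q^ru)^2}-2\sum_{r\ge1}\frac{q^r}{(1-q^r)^2}.
\]
For $j=0$ and $1\le k\le M$, this tends to the distinct non-zero numbers $\zeta^k/(1-\zeta^k)^2$. For $1\le j\le M$ and $k\in\ZZ/N$, it is $t^j(\zeta^k+O(t))$. So, after a translation, Lemma \ref{lem_vanish} applies with $k_j=(M+1-j)N$ for $1\le j\le M$. It gives $\langle p,\Psi\rangle=O(|q|^\varepsilon)$ on the fundamental domain. Since $\Delta=q+O(q^2)$, the function $f_\Psi$ is bounded there.

By homogeneity, and because $\Delta$ has weight $12$, the function $\rho(g)f_\Psi$ is $f_{\beta_g^{-1}\Psi}$ times a scalar of modulus one which does not depend on $\Psi$. The last statement now follows from \eqref{eq_spec} and \eqref{eq_anosov}.
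\end{proof}

\subsection{The lower bound}
It remains to compare the weight with the growth of the monodromy.

\begin{thm}\label{thm_opt}
We have $\displaystyle\liminf_{n\to\infty}\frac{D_n}{n^{3/2}}\ge\frac{2\sqrt2}{15}$.
\end{thm}

\begin{proof}
We first show that $D_n\ge w$ when $n=(N^2-1)/2$. Let $\mathcal F$ be a minimal non-zero subspace of the space of Proposition \ref{pro_form} which is stable under all $\rho(g)$. The operators $\rho(g)\rho(g')$ and $\rho(g'g)$ differ by a scalar of modulus one. By Burnside's theorem, finitely many $\rho(g_i)$ span $\End(\mathcal F)$. The traces of the $\rho(g)\rho(g_i)$ on $\mathcal F$ are $O(\|g\|^{D_n})$, and the trace form is non-degenerate. Hence $\rho(g)$ has norm $O(\|g\|^{D_n})$ on $\mathcal F$.

Let $|\tau|\le2$, and write $\tau=g\tau_0$ with $\tau_0$ in the fundamental domain. Then
\[
c^2+d^2\le2|c\tau_0+d|^2,\qquad a^2+b^2\le2|a\tau_0+b|^2\le8|c\tau_0+d|^2.
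\]
So for $f\in\mathcal F$ we have, uniformly in $\tau$,
\[
|f(\tau)|=|c\tau_0+d|^{-w}\,|(\rho(g)f)(\tau_0)|=O\big(|c\tau_0+d|^{D_n-w}\big).
\]
Now $|c\tau_0+d|^2=\mathrm{Im}\,\tau_0/\mathrm{Im}\,\tau$ tends to infinity as $\mathrm{Im}\,\tau\to0$. If $D_n<w$, then $f$ tends uniformly to zero along the real segment $[-1,1]$. By the reflection principle $f=0$, which contradicts $\mathcal F\ne0$. Thus $D_n\ge w$.

By \eqref{eq_theta}, as $N\to\infty$,
\[
\varepsilon=\big(1+o(1)\big)\,\eta\,N^{1/2}\cdot\tfrac25M^{5/2}=\big(\tfrac15+o(1)\big)\,\eta\,n^{3/2}.
\]
Hence $w=\big(\frac{12}5-2+o(1)\big)\eta\,n^{3/2}$. The sequence $D_n$ is non-decreasing, and the ratio of consecutive numbers $(N^2-1)/2$ tends to $1$. So $\liminf D_n/n^{3/2}\ge\frac25\eta$. Finally let $\kappa$ tend to $\frac12$, so that $\eta$ tends to $\sqrt2/3$.
\end{proof}

\end{document}
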